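\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\Int}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Syst}{Syst_1}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}

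\title{Short systoles without totally geodesic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given $n\geq3$ and $\epsilon>0$, we construct a compact hyperbolic $n$-manifold of systole less than $\epsilon$ which contains no immersed closed totally geodesic submanifold of any dimension from $2$ to $n-1$. The shortest geodesic can be prescribed: every loxodromic element of an admissible orthogonal group over a totally real field other than $\Q$ occurs. The manifolds come from an inbreeding construction along walls which are not totally geodesic.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Hyp^n$ is real hyperbolic space, and a compact hyperbolic $n$-manifold is a quotient $M=\Pi\backslash\Hyp^n$ by a torsion-free cocompact lattice. Its \emph{systole} $\Syst(M)$ is the least length of a closed geodesic. We call $M$ \emph{plane-free} if it has no immersed closed totally geodesic submanifold of dimension $k$ with $2\leq k\leq n-1$. Equivalently, no $k$-dimensional subspace of $\Hyp^n$ has a cocompact stabiliser in $\Pi$.

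Compact hyperbolic manifolds with arbitrarily small systole were found by Agol \cite{Ag06} for $n=4$, and by Belolipetsky and Thomson \cite{BT} and Bergeron, Haglund and Wise \cite{BHW} for all $n$. These examples are quasi-arithmetic \cite{Th}, and Douba \cite{Do} gave others which are not. Douba and Huang \cite{DH} then proved that the systoles are dense in $(0,\infty)$ and include the logarithms of all Salem numbers. Huang and Zevenbergen \cite{HZ} showed that any orientation-preserving loxodromic element of an admissible orthogonal group can represent the shortest geodesic.

All these constructions cut and reglue along closed totally geodesic hypersurfaces, which survive in the resulting manifold. This reflects a wider gap in the stock of examples. A non-arithmetic manifold has only finitely many maximal totally geodesic submanifolds of dimension at least $2$ \cite{FLMS,BFMS}, and plane-free $3$-manifolds are well known \cite{MR}. For $n\geq4$, however, the non-arithmetic manifolds obtained from reflection groups or by gluing contain totally geodesic hypersurfaces, and no arithmetic manifold is plane-free (see \cite{BBKS}). We know of no earlier plane-free manifold of dimension $n\geq4$, whatever its systole. For even $n\geq4$ we know of none without a totally geodesic hypersurface.

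Let $K\subset\R$ be a totally real number field. A quadratic form $f$ over $K$ is \emph{admissible} if it has signature $(n,1)$ and its other Galois conjugates are positive definite. We identify $G=\Isom(\Hyp^n)$ with the group of real isometries of $f$ preserving each sheet of the hyperboloid $f=-1$. Let $G_K$ be the subgroup of matrices with entries in $K$. We prove:

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $f$ be an admissible form over $K\neq\Q$, and let $g\in G_K$ be loxodromic. There is a torsion-free cocompact lattice $\Pi<G_K$ containing $g$ such that $M=\Pi\backslash\Hyp^n$ is plane-free and $\Syst(M)$ is the translation length of $g$.
\end{theorem}

If $g$ preserves orientation, we may pass to the orientation cover of $M$. Since $G_K$ is dense in $G$, we obtain the following strengthening of \cite[Theorem~1.1]{BT}, \cite[Theorem~1]{DH} and \cite[Corollary~4]{HZ}.

\begin{corollary}\label{cor:dense}
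For each $n\geq3$ and $\epsilon>0$ there is a plane-free compact orientable hyperbolic $n$-manifold with $\Syst(M)<\epsilon$. More generally, the length and holonomy of a shortest geodesic in such a manifold can be made arbitrarily close to any given point of $(0,\infty)\times\SO(n-1)$.
\end{corollary}

The proof replaces hyperplanes by \emph{walls}, which are convex cocompact sets that separate $\Hyp^n$ but contain no plane. One wall is placed in finite covers of two arithmetic orbifolds whose groups together generate a dense subgroup, and the covers are reglued crosswise, as in \cite{HZ}. The main work is to place so many disjoint copies of the wall that every plane crosses them in every possible position. An invariant of a closed totally geodesic submanifold would then have a discrete orbit under a dense group, which is impossible. This last step is related in spirit to the angle rigidity of \cite{FLMS}.

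In Sect.~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from two propositions. The first, which provides walls, is proved in Sect.~\ref{sec:walls}. The second, which packs them, is proved in Sect.~\ref{sec:packing}. Sect.~\ref{sec:remarks} lists some consequences and limitations.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Conventions}
A \emph{plane} is a $2$-dimensional totally geodesic subspace, and a \emph{disc} is a metric disc in a plane. A hyperplane \emph{cuts} a plane if the plane has points strictly on both sides of it. A hyperplane is \emph{rational} if it has a normal vector in $K^{n+1}$. Rational hyperplanes are dense among all hyperplanes.

By an \emph{arithmetic group} we mean a finite-index subgroup of the stabiliser in $G_K$ of an $\Int_K$-lattice in $K^{n+1}$. These groups are commensurable with each other, and they are cocompact because $K\neq\Q$. Under an arithmetic group $\Gamma$, a rational hyperplane has a locally finite orbit and a cocompact stabiliser. A subgroup acting cocompactly on a non-empty closed convex set is quasiconvex. If $\Gamma_A,\Gamma_B<\Gamma$ act cocompactly on closed sets $A,B$, then $\{\gamma\in\Gamma:\dist(A,\gamma B)\leq R\}$ is a finite union of double cosets $\Gamma_A\gamma\Gamma_B$.

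Arithmetic groups are virtually compact special, and their quasiconvex subgroups are separable \cite{BHW,HW}. We use two consequences.
\begin{enumerate}
\item[(S1)] Every translate of a product of finitely many quasiconvex subgroups of $\Gamma$ is closed in the profinite topology \cite{Mi}. Thus a finite union of such sets which misses $1$ misses a normal subgroup of finite index.
\item[(S2)] Let $\Gamma$ be torsion-free, and let $P_1,\dots,P_s$ be quasiconvex subgroups such that $\gamma P_i\gamma^{-1}\cap P_j\neq1$ only if $i=j$ and $\gamma\in P_i$. There are finite-index subgroups $\dot P_i<P_i$ with the following property. For any finite-index normal subgroups $N_i\lhd P_i$ contained in $\dot P_i$, some finite-index normal subgroup of $\Gamma$ meets each $P_i$ exactly in $N_i$.
\end{enumerate}
Statement (S2) follows from Wise's malnormal special quotient theorem \cite{Wi,AGM}. Indeed, for suitable $\dot P_i$ the quotient of $\Gamma$ by the normal closure of the $N_i$ is residually finite, and the finite groups $P_i/N_i$ embed in it \cite{Os}.

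A \emph{wall} consists of a non-empty closed convex set $C\subset\Hyp^n$ containing no plane, a partition of $\Hyp^n\setminus C$ into two open sets $O^+$ and $O^-$, called its \emph{sides}, and a subgroup $\Lambda$ of an arithmetic group which preserves each side and acts cocompactly on $C$.

\begin{lemma}\label{lem:disc}
For a wall $C$ and any $r$, the discs in the $r$-neighbourhood of $C$ have bounded radius.
\end{lemma}

\begin{proof}
Otherwise cocompactness gives a plane at bounded distance from $C$. A geodesic line at bounded distance from a closed convex subset of $\Hyp^n$ lies in that subset, so the plane lies in $C$.
\end{proof}

\begin{proposition}\label{prop:wall}
Let $D^+$ and $D^-$ be disjoint open half-spaces bounded by ultraparallel rational hyperplanes. There is a wall with $D^+\subset O^+$ and $D^-\subset O^-$.
\end{proposition}

\subsection{The groups and the wall}\label{sec:data}
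Only finitely many angles $\theta\in\pi\Q\cap[0,\pi]$ have $\cos^2\theta\in K$. Hence there are two rational hyperplanes meeting at an irrational multiple of $\pi$. The reflection in each preserves an $\Int_K$-lattice, so the two reflections lie in arithmetic groups $\Gamma$ and $\Gamma'$. The group $\Delta=\langle\Gamma,\Gamma'\rangle$ is not discrete. By Borel density, the Lie algebra of its closure is an ideal in the simple Lie algebra of $G$. Therefore
\begin{equation}\label{eq:dense}
\overline\Delta\supset G^\circ .
\end{equation}
Put $\Gamma_0=\Gamma\cap\Gamma'$.

By Moore's ergodicity theorem, almost every hyperplane has a dense $\Gamma_0$-orbit. Choose such a hyperplane $H$ close to one orthogonal to the axis of $g$. Choose $D^\pm$ as in Proposition~\ref{prop:wall}, with boundaries close to $H$ and with $D^+$ facing the attracting fixed point of $g$. Every plane is cut by a $\Gamma_0$-translate of $H$. Cutting is an open condition, and every plane has a $\Gamma_0$-translate in a fixed compact set of planes. So, if $\partial D^\pm$ are close enough to $H$, then
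\begin{equation}\label{eq:cut}
\text{every plane is cut by both $\gamma\,\partial D^+$ and $\gamma\,\partial D^-$ for some $\gamma\in\Gamma_0$.}
\end{equation}
We may also assume that $\Hyp^n\setminus D^+$ and $g(\Hyp^n\setminus D^-)$ have disjoint closures in $\Hyp^n\cup\partial\Hyp^n$.

Let $(C,O^\pm,\Lambda)$ be given by Proposition~\ref{prop:wall}. After replacing $\Lambda$ by a finite-index subgroup, both $\Lambda$ and $g\Lambda g^{-1}$ lie in $\Gamma_0$. We have $gC\subset O^+$ and $C\subset gO^-$. Moreover $g^jC\subset g(\Hyp^n\setminus D^-)$ for $j\geq1$, so for every $r$
\begin{equation}\label{eq:bounded}
\text{the points within $r$ of both $C$ and }\textstyle\bigcup_{j\geq1}g^jC\text{ form a bounded set.}
\end{equation}

A \emph{copy} of the wall, relative to $\Gamma$, is a coset $m\Lambda$ with $m\in\Gamma$ (\emph{first kind}) or $m\in\Gamma g$ (\emph{second kind}). Copies of different kinds are regarded as distinct. Geometric statements about $m\Lambda$ refer to the set $mC$ and its sides $mO^\pm$. The copies form a locally finite $\Gamma$-invariant family. For a subgroup $\widehat\Gamma<\Gamma$, let $\cB$ be the union of two $\widehat\Gamma$-orbits: that of the copy $\Lambda$ of the first kind, and that of the copy $g\Lambda$ of the second kind.

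\begin{proposition}\label{prop:pack}
For every sufficiently large $\ell$ there is $\ell'$ with the following property. Given $R>0$ and a finite-index subgroup $\Gamma_\flat<\Gamma$, there are a torsion-free finite-index subgroup $\widehat\Gamma<\Gamma_\flat$ and a non-empty $\widehat\Gamma$-invariant set $\cS$ of copies of the first kind, disjoint from $\cB$, such that:
\begin{enumerate}
\item[(i)] Distinct members of $\cS\cup\cB$ are more than $R$ apart, unless they lie in the two different orbits forming $\cB$.
\item[(ii)] Let $P$ be a plane, let $p\in P$ be at distance at least $\ell$ from all members of $\cS\cup\cB$, and let $\beta\in\Gamma$. Then there are $\gamma\in\beta\Gamma_0$ with $\gamma\Lambda\in\cS$ and a path in $P$ starting at $p$ which meets no member other than $\gamma\Lambda$. The path ends on the side of $\gamma C$ opposite to $p$, at distance at least $\ell$ from $\gamma C$, and it has length at most $\ell'$ after its first point in $\gamma C$.
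\end{enumerate}
The same holds for $\Gamma'$.
\end{proposition}

\subsection{The gluing}
Fix $\ell$ and $\ell'$ which serve for both $\Gamma$ and $\Gamma'$. Let $R$ be large. It will be subject to finitely many lower bounds, all depending only on the data chosen so far.

By residual finiteness, choose a finite-index normal subgroup $\Lambda_1\lhd\Lambda$ whose non-trivial elements move every point by more than $R$. Using (S1), choose a finite-index subgroup $\Gamma_\flat<\Gamma$ with the same displacement property, such that $\Gamma_\flat\cap\Lambda\subset\Lambda_1$, $\Gamma_\flat\cap g\Lambda g^{-1}\subset g\Lambda_1g^{-1}$, and
\begin{equation}\label{eq:pair}
\gamma\in\Gamma_\flat,\quad \dist(C,\gamma gC)\leq R\quad\Longrightarrow\quad \gamma g\in\Lambda_1g\Lambda_1 .
\end{equation}
Apply Proposition~\ref{prop:pack}. Do the same for $\Gamma'$, and denote the resulting objects by primes.

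By (i) and \eqref{eq:pair}, the members of $\cS\cup\cB$ are pairwise disjoint. A loxodromic element preserving a closed convex set has its axis in that set, so the stabilisers in $\widehat\Gamma$ of orbit representatives satisfy the hypothesis of (S2). The same is true for $\widehat\Gamma'$. Take a finite-index normal subgroup $\Lambda_*\lhd\Lambda$, contained in $\Lambda_1$, and small enough for both applications of (S2). We get finite-index normal subgroups $\widetilde\Gamma\lhd\widehat\Gamma$ and $\widetilde\Gamma'\lhd\widehat\Gamma'$ in which the stabiliser of every member $m\Lambda$ is $m\Lambda_*m^{-1}$.

Put $N=\widetilde\Gamma\backslash\Hyp^n$, $N'=\widetilde\Gamma'\backslash\Hyp^n$ and $W=\Lambda_*\backslash C$. Let $U$ be a small convex open neighbourhood of $W$ in $\Lambda_*\backslash\Hyp^n$. The sides of $C$ partition $U\setminus W$ into open sets $U^\pm$. For each $\widetilde\Gamma$-orbit of members choose a member $m\Lambda$ and a representative $m$. In $\cB$ we take $m\in\widehat\Gamma$ or $m\in\widehat\Gamma g$ according to the kind, with $m=1$ and $m=g$ for the orbits of $\Lambda$ and $g\Lambda$. These choices give disjoint embeddings of $U$ in $N$, and we proceed likewise in $N'$. The images of $W$ are called \emph{ordinary} if they come from $\cS$ or $\cS'$, and \emph{special} otherwise.

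To \emph{exchange} two images $W_1,W_2$, remove them and attach two new copies of $U$. The first is attached along $U^+$ at $W_1$ and along $U^-$ at $W_2$. The second is attached along $U^-$ at $W_1$ and along $U^+$ at $W_2$. The result is again a compact hyperbolic manifold without boundary.

Take finitely many copies of $N$ and of $N'$ so that the two collections have equally many ordinary images. Match these images bijectively and exchange each pair. In one copy of $N$, also exchange the two special images given by $m=1$ and $m=g$. The other special images stay in place.

A shortest segment $[z,z']$ from $C$ to $gC$ has its interior in $O^+\cap gO^-$, and by (i) it meets no other member. Let $M$ be the component containing its image in the chosen copy of $N$. Write $M=\Pi\backslash\widetilde M$ with $\widetilde M=\Hyp^n$.

The lifts to $\widetilde M$ of all the images of $W$, exchanged or not, will be called the \emph{walls of $\widetilde M$}. They are disjoint and locally finite. Each has the form $mC$, where $m\in G$ is determined up to $\Lambda_*$, and its stabiliser in $\Pi$ is $m\Lambda_*m^{-1}$. We call the elements of $m\Lambda_1$ its \emph{markings}.

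A point of $\widetilde M$ off the walls lies over a point of $N$ or of $N'$. Near it, the projection is an isometry $\xi\in G$ followed by $\Hyp^n\to N$ or $\Hyp^n\to N'$. We call $\xi$ a \emph{chart}. It is determined up to left multiplication by $\widetilde\Gamma$ or $\widetilde\Gamma'$. Passing through a wall multiplies a chart on the left by an element $m_2m_1^{-1}\in G_K$, where $m_1\Lambda$ and $m_2\Lambda$ are the members involved. Normalise the chart along the interior of $[z,z']$ to be the identity. Then all charts lie in $G_K$, and hence $\Pi<G_K$. The path which follows $[z,z']$ and continues inside $gC$ to $gz$ closes up in $M$, and shows that $g\in\Pi$.

\subsection{The systole}
Fix a point $o\in\Hyp^n$.

\begin{lemma}\label{lem:chain}
For every $r$ there is $r'$, depending only on $r,C,g,o$, such that the following holds when $R>2r+2r'$. If a ball $B(x,r)\subset\widetilde M$ meets at least two walls, then there is $m\in G$ such that every wall meeting it has a marking $mg^i$, $i\in\Z$, with $\dist(x,mg^io)\leq r'$.
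\end{lemma}

\begin{proof}
Call two walls adjacent if they are joined by a segment in the ball whose interior misses all walls. The walls meeting the ball form a connected graph under adjacency. Apply (i) and \eqref{eq:pair} in a chart along such a segment. They show that two adjacent walls are special and have markings $m$ and $mg$, in some order. By \eqref{eq:bounded}, both $mo$ and $mgo$ lie within some $r'=r'(r,C,g,o)$ of $x$. Since $R>2r'$, a wall has at most one marking which sends $o$ to within $r'$ of $x$. These preferred markings of adjacent walls therefore differ by $g^{\pm1}$, and the lemma follows.
\end{proof}

Let $t$ be the translation length of $g$, and suppose that $1\neq\gamma\in\Pi$ has translation length at most $t$. The manifolds $N$ and $N'$ have systole greater than $R$, so the axis of $\gamma$ contains a point $x$ of some wall $E$. The displacement property of $\Lambda_1$ gives $\gamma E\neq E$. By Lemma~\ref{lem:chain} with $r=t+1$, the walls $E$ and $\gamma E$ have markings $m$ and $mg^i$ sending $o$ to within $r'$ of $x$. Now $\gamma m$ is also a marking of $\gamma E$, and $\dist(\gamma mo,mg^io)\leq2r'+t<R$. Hence $\gamma=mg^im^{-1}$ with $i\neq0$. This proves $\Syst(M)=t$.

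\subsection{Totally geodesic submanifolds}
Call a point of $\widetilde M$ \emph{free} if it is at distance at least $\ell$ from all walls.

\emph{Every plane in $\widetilde M$ has a free point.} By Lemma~\ref{lem:disc}, there is $r_1$ such that no disc of radius $r_1$ lies within $\ell$ of $C$. By \eqref{eq:bounded}, the points within $\ell$ of two different sets $g^iC$ lie within some distance $r_2$ of the axis of $g$. Choose $r_3$ so that no disc of radius $r_3$ lies within $r_1+r_2$ of a line. Apply Lemma~\ref{lem:chain} to a ball of radius $r_1+r_3+\ell$ centred on the given plane. We find a disc of radius $r_1$ in the plane, no point of which is within $\ell$ of two walls. If it had no free point, then by connectedness it would lie within $\ell$ of a single wall, contrary to the choice of $r_1$.

Fix a plane $P\subset\widetilde M$. Let $\cX$ be the union of the cosets $\Gamma\xi$, where $\xi$ runs over the charts at free points of $P$ lying over $N$. Let $\cX'$ be the corresponding union of cosets $\Gamma'\xi$ for $N'$. We claim that $\cX=\cX'$.

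Let $\xi$ be a chart at a free point $p\in P$ over $N$, and let $\beta\in\Gamma$. Apply (ii) to $\xi P$, $\xi p$ and $\beta$, and pull the path back by $\xi$. It stays over $N$ until it reaches an ordinary wall, and then remains within $\ell'$ of that wall. By (i), the $R/2$-neighbourhood of the wall consists of the wall itself, one side lying over $N$, and the other side lying over $N'$. As $R>2(\ell+\ell')$, the path ends at a free point of $P$ over $N'$. A chart there is $\gamma'\gamma^{-1}\xi$, with $\gamma'\in\Gamma'$ and $\gamma\in\beta\Gamma_0$. Hence $\beta^{-1}\xi\in\cX'$. Thus $\cX\subset\cX'$, and the claim follows by symmetry. Consequently
\begin{equation}\label{eq:invariant}
\cX\neq\emptyset\quad\text{and}\quad\Delta\cX=\cX .
\end{equation}

Suppose now that $F\subset\widetilde M$ is a subspace with $2\leq\dim F\leq n-1$ whose stabiliser $\Pi_F$ acts cocompactly on it. Take $P\subset F$. The matrices commuting with $\Pi_F$ form a vector space defined over $K$, and it contains the orthogonal projection onto the linear span of $F$. So it contains a non-scalar matrix $u$ with entries in $K$.

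Modulo $\Pi_F$, the free points of $F$ are covered by finitely many balls, each carrying a single chart. If $\xi$ is a chart at $p$ and $h\in\Pi_F$, then $\xi h^{-1}$ is a chart at $hp$, and both charts give the same conjugate $\xi u\xi^{-1}$. Hence
\[
\{\xi u\xi^{-1}:\xi\in\cX\}
\]
is a finite union of $\Gamma$-conjugacy classes of matrices over $K$. The entries of these matrices have bounded denominators. Their images under the other embeddings of $K$ are bounded, since $f$ is definite there. So the set is closed and discrete in the space of real matrices. By \eqref{eq:invariant} and \eqref{eq:dense} it is invariant under conjugation by the connected group $G^\circ$, which must then centralise each of its elements. But only scalars commute with $G^\circ$. This contradiction shows that $M$ is plane-free. \hfill\qed

\section{Walls without planes}\label{sec:walls}

We prove Proposition~\ref{prop:wall}. Scale $f$ so that its bilinear form $(\cdot,\cdot)$ is integral on $\Int_K^{n+1}$. In this section $\Gamma$ is the stabiliser of that lattice, and $\Gamma(q)$ is its principal congruence subgroup of level $q\in\Z_{>0}$. We have $|\Gamma:\Gamma(q)|\leq q^b$, where $b=[K:\Q](n+1)^2$. Put $H^\pm=\partial D^\pm$, and let $o$ be the midpoint of their common perpendicular.

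By cocompactness and the density of rational hyperplanes, there is a finite union $\cA$ of $\Gamma$-orbits of rational hyperplanes such that
\begin{equation}\label{eq:arr}
\text{every segment of length $1$ crosses a member of $\cA$ at an angle greater than $\pi/4$.}
\end{equation}
We include $H^\pm$ in $\cA$. The first step is to thin out $\cA$.

\begin{lemma}\label{lem:sparse}
For every $R$ there are $q$ and a $\Gamma(q)$-invariant family $\cA_0\subset\cA$ containing $H^\pm$ such that:
\begin{enumerate}
\item[(a)] every plane is cut by a member of $\cA_0$;
\item[(b)] every ball of radius $R$ meets at most $k=6b+2$ members;
\item[(c)] no member other than $H^\pm$ meets $B(o,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a quantitative form of the congruence argument in \cite[Lemma~3.1]{BT}. Choose integral normal vectors for $\cA$ lying in finitely many $\Gamma$-orbits. If $v$ is one of them and $\gamma\in\Gamma(q)$, then $\alpha=(\gamma v,v)-(v,v)$ lies in $q\Int_K$. At the definite places, the Cauchy--Schwarz inequality bounds the conjugates of $\alpha$ uniformly, and shows that $\alpha=0$ only if $\gamma v=v$. If $\alpha\neq0$, its norm is at least $q^2$ in absolute value, so $|\alpha|\geq cq^2$. Here and below $c>0$ is independent of $q$. Thus, for large $q$, distinct hyperplanes of $\cA$ in the same $\Gamma(q)$-orbit are more than $\log q$ apart.

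Select the $\Gamma(q)$-orbits in $\cA$ independently, each with probability $q^{-1/6}$. Put $r=\frac13\log q$, and consider a plane $P$ with a point $p\in P$. By \eqref{eq:arr}, each ray from $p$ in $P$ crosses a hyperplane at an angle greater than $\pi/4$, at a distance between $r-1$ and $r$ from $p$. Such a hyperplane has visual diameter $O(e^{-r})$ from $p$. We therefore obtain at least $cq^{1/3}$ hyperplanes, and they lie in distinct orbits. For each of them, the disc $P\cap B(p,r+1)$ has points on both sides at distance more than $1/2$. The probability that none is selected is at most $\exp(-cq^{1/6})$. Modulo $\Gamma(q)$, every disc of radius $r+1$ is within Hausdorff distance $1/2$ of one of $q^{O(1)}$ fixed discs. Hence (a) holds with probability tending to $1$ as $q\to\infty$.

Modulo $\Gamma(q)$, every ball of radius $R$ lies in one of $O(q^b)$ balls of radius $R+1$. Each of these meets a bounded number of hyperplanes of $\cA$, all in distinct orbits once $q$ is large. The probability that one of the balls meets more than $6b$ selected hyperplanes is $O(q^{b-(6b+1)/6})$, which tends to $0$. So does the probability that $B(o,R)$ meets a selected hyperplane. Take an outcome avoiding all these failures, and add the orbits of $H^+$ and $H^-$.
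\end{proof}

Let $Y$ be the connected component of $\bigcup\cA_0$ containing $H^+$.

\begin{lemma}\label{lem:cluster}
If $R$ is large enough, then $Y$ is quasiconvex and does not contain $H^-$.
\end{lemma}

\begin{proof}
Choose $\delta_k$ so that each side of a geodesic polygon with at most $k+1$ sides lies within $\delta_k$ of the union of the others. Disjoint rational hyperplanes are ultraparallel, since $f$ is anisotropic. Also, there are only finitely many $\Gamma$-orbits of pairs $w,w'\in\cA$ at distance at most $\delta_k$. Hence there is $b_0$, independent of $R$, with two properties. If $w\cap w'=\emptyset$, the points of $w$ within $\delta_k$ of $w'$ form a set of diameter at most $b_0$. If $w\cap w'\neq\emptyset$, any points $x\in w$ and $x'\in w'$ at distance at most $\delta_k$ are joined in $w\cup w'$ by a path of length at most $b_0$.

Let $\sigma$ be a shortest path in $Y$ of length $t<R$, whose ends are at distance $d$ in $\Hyp^n$. It meets at most $k$ hyperplanes of $\cA_0$, and by minimality it meets each in a geodesic segment or a point. So it consists of at most $k$ segments $\sigma_i$, each lying in a hyperplane. For $j\neq i$, the points of $\sigma_i$ within $\delta_k$ of $\sigma_j$ form an interval of length at most $b_0$. If the two hyperplanes are disjoint, this is the first property. If they meet, then by minimality each such point is within $b_0$ of $\sigma_j$ along $\sigma$. Closing up $\sigma$ by a segment of length $d$, we conclude that
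\[
t\leq k(d+2\delta_k+kb_0).
\]

By the local-to-global principle for quasi-geodesics \cite[Ch.~3]{CDP}, for large $R$ all shortest paths in $Y$ are quasi-geodesics, with constants independent of $R$. In particular $Y$ is quasiconvex. If $H^-\subset Y$, the ends of the common perpendicular of $H^\pm$ are joined in $Y$ by a path of length bounded independently of $R$. For large $R$ this contradicts (c).
\end{proof}

Let $Z$ be the closure of the component of $\Hyp^n\setminus\bigcup\cA_0$ containing $o$. It is a convex polyhedron with facets in $H^+$ and $H^-$, and by (a) it contains no plane. The $\Gamma(q)$-translates of $Y$ and of $Z$ form locally finite families. Hence the stabilisers of $Y$ and $Z$ in $\Gamma(q)$ act cocompactly on them, and their intersection $\Lambda$ acts cocompactly on $Y\cap Z$. Both stabilisers are quasiconvex, and therefore so is $\Lambda$. It follows that $\Lambda$ acts cocompactly on the closed convex hull $C$ of $Y\cap Z$. As $C\subset Z$, it contains no plane.

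Each facet of $Z$ bounds an open half-space disjoint from $Z$, and these half-spaces cover $\Hyp^n\setminus Z$. Two of them are disjoint whenever their hyperplanes are disjoint. Let $O^+$ be the union of those whose hyperplanes lie in $Y$. It is disjoint from the remaining half-spaces, so its boundary lies in $Y\cap Z\subset C$. Hence $O^-=\Hyp^n\setminus(C\cup O^+)$ is open. Both sets are $\Lambda$-invariant. Finally $D^+\subset O^+$, and $D^-\subset O^-$ by Lemma~\ref{lem:cluster}. \hfill\qed

\section{Packing copies of a wall}\label{sec:packing}

We prove Proposition~\ref{prop:pack}, with the notation of Sect.~\ref{sec:data}. The argument for $\Gamma'$ is identical. We construct covers in which the copies stay bounded while every plane spreads out exponentially, and then choose copies at random. Keeping walls bounded in a large cover and colouring them randomly is an idea from \cite{Ag13}. Our covers come from a right-angled Coxeter group attached to hyperplanes, as in \cite{BHW}, with extra commutation relations.

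\subsection{Trees in planes}
There is $r_0\geq1$, and for each $\ell$ there is $\ell_2$, with the following property. For every plane $P$, point $x\in P$ and $\beta\in\Gamma$, there are $\gamma\in\beta\Gamma_0$ and $x^\pm\in P$ such that
\begin{equation}\label{eq:exit}
\dist(x,\gamma C)<r_0,\qquad \dist(x,x^\pm)\leq\ell_2,\qquad B(x^\pm,\ell+1)\subset\gamma D^\pm .
\end{equation}
Indeed, the normal core of $\Gamma_0$ in $\Gamma$ acts cocompactly on pointed planes and preserves each coset $\beta\Gamma_0$. Apply \eqref{eq:cut} to $\beta^{-1}P$. A compact fundamental set is then covered by finitely many compact sets, on each of which a single $\gamma\in\beta\Gamma_0$ has both $\gamma\,\partial D^\pm$ cutting $P$. These choices determine $r_0$ independently of $\ell$, and compactness gives $\ell_2$.

We say that a set is \emph{near} a copy if their distance is less than $r_0$. It is near an orbit of copies if it is near some copy in the orbit.

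We use a standard fact about broken geodesics. There is $\delta\geq1$ such that:
\begin{enumerate}
\item[(B)] If all angles of a broken geodesic are at least $\pi/4$, and all sides except the first and last have length at least $\delta$, then the path is injective and lies within Hausdorff distance $\delta$ of the segment joining its ends. Points at distance $t$ along it are at distance at least $t/2-\delta$ in $\Hyp^n$.
\end{enumerate}
Call a segment \emph{loose} if it is not contained in the closed $(r_0+3\delta)$-neighbourhood of any copy.

\begin{lemma}
There is $L\geq\delta$ such that every sector of angle $\pi/4$ in a plane contains a loose segment of length $L$ starting at its vertex.
\end{lemma}

\begin{proof}
Suppose not. By cocompactness and local finiteness, there is then an infinite sector each of whose rays lies in one of finitely many of these neighbourhoods. By the Baire category theorem, one neighbourhood contains a subsector. It then contains arbitrarily large discs, contrary to Lemma~\ref{lem:disc}.
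\end{proof}

From any point of a plane we can now grow a rooted binary tree in that plane, with loose edges of length $L$. At each vertex one new edge turns left and one turns right, each through an angle in $[\pi/4,\pi/2]$. At the root the incoming direction is arbitrary. The word \emph{tree} will always mean a tree of this form. Fact (B) applies to its arcs. Put
\[
L_1=2L+8\delta,\qquad \ell_1=L_1+5 .
\]

\subsection{The covers}

\begin{lemma}\label{lem:covers}
Given $R$ and $\Gamma_\flat$, there are $a\geq1$ and torsion-free subgroups $\Gamma_T<\Gamma_\flat$, $T=1,2,\dots$, such that, with $N_T=\Gamma_T\backslash\Hyp^n$:
\begin{enumerate}
\item[(a)] $|\Gamma:\Gamma_T|\leq e^{aT}$.
\item[(b)] Distinct copies in the same $\Gamma_T$-orbit are more than $R$ apart, and the image of each copy in $N_T$ has diameter at most $a$.
\item[(c)] Let $y,y'$ be points of depth at most $T$ in a tree. Their images in $N_T$ are at distance at least $\dist(y,y')/a-a$. If both are near the same $\Gamma_T$-orbit of copies, then $\dist(y,y')<\ell_1$.
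\end{enumerate}
\end{lemma}

It is important that $\ell_1$, unlike $a$, does not depend on $R$.

\begin{proof}
Let $\cA$ be a finite union of $\Gamma$-orbits of rational hyperplanes satisfying \eqref{eq:arr}. Call $w,w'\in\cA$ \emph{linked} if they meet or are near a common copy. The set of $\gamma\in\Gamma$ for which $w$ and $\gamma w'$ are linked is a finite union of sets of the forms
\[
\Gamma_w\gamma_1\Gamma_{w'},\qquad
\Gamma_w\gamma_1\Lambda\gamma_2\Gamma_{w'},\qquad
\Gamma_w\gamma_1(g\Lambda g^{-1})\gamma_2\Gamma_{w'},
\]
where $\Gamma_w$ and $\Gamma_{w'}$ are the stabilisers. There are finitely many orbits of pairs $w,w'$ at distance at most $\ell_1$. By (S1) and Selberg's lemma, there is a torsion-free finite-index normal subgroup $\Gamma_\circ\lhd\Gamma$ contained in $\Gamma_\flat$ such that:
\begin{enumerate}
\item distinct copies in one $\Gamma_\circ$-orbit are more than $R$ apart;
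\item distinct hyperplanes of $\cA$ in one $\Gamma_\circ$-orbit are more than $\ell_1$ apart;
\item if $w,w'\in\cA$ are unlinked and $\dist(w,w')\leq\ell_1$, then $w$ and $\gamma w'$ are unlinked for all $\gamma\in\Gamma_\circ$.
\end{enumerate}

Let $Q$ be the right-angled Coxeter group with one generator, or \emph{letter}, for each $\Gamma_\circ$-orbit in $\cA$. Two letters commute exactly when the orbits have linked representatives. Let $s$ be the number of letters. Recall from \cite{Da} that a word is reduced if any two occurrences of the same letter are separated by a letter not commuting with it. Recall also that a reduced word for an element of the subgroup generated by a set of letters uses only those letters.

For points $y,y'$ off the hyperplanes, let $\omega(y,y')\in Q$ be the word read along a generic path from $y$ to $y'$. Hyperplanes through a common subspace of codimension $2$ have commuting letters, so $\omega$ does not depend on the path. It is $\Gamma_\circ$-invariant and satisfies $\omega(y,y'')=\omega(y,y')\omega(y',y'')$. Fixing $y_0$, we get a homomorphism $\varphi\colon\Gamma_\circ\to Q$ with $\varphi(\gamma)=\omega(y_0,\gamma y_0)$, and every $\omega(y,\gamma y)$ is conjugate to $\varphi(\gamma)$. The word length of $\omega(y,y')$ is at most $a_0(\dist(y,y')+1)$ for some constant $a_0$.

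The points near a copy form an open convex set, and the hyperplanes meeting this set are pairwise linked. Hence
\begin{equation}\label{eq:clique}
\text{for $y,y'$ near a given copy, $\omega(y,y')$ lies in a subgroup $(\Z/2)^j$ generated by letters,}
\end{equation}
where the subgroup depends only on the copy and $j\leq s$.

Now let $y,y'$ be points of a tree. After an arbitrarily small perturbation, the segment $[y,y']$ is generic and lies within Hausdorff distance $2\delta$ of the arc of the tree between the original points. Every subsegment $J$ of length at least $L_1$ has a whole edge in its $2\delta$-neighbourhood: take an edge of the arc passing within $2\delta$ of the midpoint of $J$.

Suppose that $[y,y']$ crosses $w\in\cA$, later reaches a point $x$ with $\dist(x,w)=1$, and continues beyond $x$ for length at least $L_1+1$. By \eqref{eq:arr}, it crosses some $w'\in\cA$ at an angle greater than $\pi/4$, at a later point $x'$ with $L_1\leq\dist(x,x')\leq L_1+1$. \emph{We claim that $w$ and $w'$ are unlinked.}

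Put $\theta=\arccos(\tanh1)<\pi/4$. As seen from $x$, all points of $w$ lie within angle $\theta$ of the perpendicular to $w$. This includes the point where $[y,y']$ crosses $w$. So for any $p\in w$ and $p'\in w'$, the broken geodesic $p,x,x',p'$ has angles at least $\pi/4$. By (B), $p\neq p'$, and $[x,x']$ lies within $\delta$ of $[p,p']$. If $p$ and $p'$ were near one copy, an edge of the tree would lie within $r_0+3\delta$ of that copy. As the edges are loose, the claim follows. By (3), the letters of $w$ and $w'$ do not commute.

By (2), the crossing of $w'$ is available before any later occurrence of the letter of $w$. Thus the word read along $[y,y']$ is reduced. By \eqref{eq:arr}, its length is at least $\dist(y,y')-1$. If $\dist(y,y')\geq L_1+4$, it contains two non-commuting letters. To see this, take for $w$ a hyperplane crossed at an angle greater than $\pi/4$ in the first unit of the segment, and note that $x$ then follows within distance $2$.

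The faithful Tits representation $Q\to\GL_s(\Z)$ sends an element of length at most $t$ to a matrix with entries at most $(2s+1)^t$ in absolute value. Let $t$ be the least integer exceeding $s+2a_0(2LT+3)$. Let $\Gamma_T$ be the kernel of $\varphi$ followed by reduction modulo $(2s+1)^t+2$. Then no non-trivial element of length at most $t$ is conjugate into $\varphi(\Gamma_T)$. The index of $\Gamma_T$ is at most exponential in $T$, which gives (a).

By \eqref{eq:clique}, the stabiliser of a copy in $\Gamma_T$ has index at most $2^s$ in its stabiliser in $\Gamma_\circ$. Together with (1), this gives (b).

For (c), let $\gamma\in\Gamma_T$. Suppose either that $\dist(y,\gamma y')\leq\dist(y,y')$, or that $y$ and $\gamma y'$ are near one copy. In both cases
\[
\omega(y',\gamma y')=\omega(y,y')^{-1}\omega(y,\gamma y')
\]
has length at most $t$, so it is trivial and $\omega(y,\gamma y')=\omega(y,y')$. In the first case we obtain $\dist(y,y')-1\leq a_0(\dist(y,\gamma y')+1)$. In the second, \eqref{eq:clique} shows that all letters of the reduced word commute, so $\dist(y,y')<L_1+4$. Nearness is an open condition, so both conclusions in (c) follow for the unperturbed points.
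\end{proof}

\subsection{The random choice}
Choose an integer $k\geq3$ with $(k-1)L-\delta\geq\ell_1$. Let $\ell\geq kL+r_0+1$, let $\ell_2$ be as in \eqref{eq:exit}, and put
\[
\ell'=2(\ell_1+\delta)+\ell_2 .
\]
We may assume $R>\ell_1+\ell_2+4kL+2r_0$. Apply Lemma~\ref{lem:covers}. We shall take $\widehat\Gamma=\Gamma_T$ for a large multiple $T$ of $k$. From now on, constants are independent of $T$.

An \emph{orbit} will mean a $\Gamma_T$-orbit of copies, and distances to orbits are measured between images in $N_T$. A ball of fixed radius in $N_T$ meets a bounded number of orbits. Mark the two orbits of $\cB$. Mark each remaining orbit of the first kind independently with probability $1/2$. Let $\cS$ be the union of the marked orbits outside $\cB$ which have no other marked orbit within distance $R$. Then (i) holds, by Lemma~\ref{lem:covers}(b).

\emph{Step 1: a separated family cannot block a tree.}
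Let $\cZ$ consist of the two orbits of $\cB$ and some further orbits which are pairwise more than $R$ apart. Call a vertex $x$ of a tree \emph{clear} for $\cZ$ if no orbit in $\cZ$ is near the subtree formed by $x$ and the $k$ levels below it.

Suppose that $x$ is clear and has depth at most $T-2k$. Since $R>4kL+2r_0$, at most three orbits of $\cZ$ are near the first $2k$ levels below $x$. Points at least $k$ levels below $x$, and below different grandchildren of $x$, are at least $\ell_1$ apart. By Lemma~\ref{lem:covers}(c), each of the three orbits is therefore near this subtree below at most one of the four grandchildren. Below some grandchild, then, all vertices $k$ levels below $x$ are clear, and there are at least two of them. By induction, if the root is clear, at least $2^{T/k-1}$ vertices of depth $T$ are joined to it by arcs which are near no orbit of $\cZ$.

\emph{Step 2: one pointed plane.}
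Fix a plane $P$, a point $p\in P$, a coset $\beta\Gamma_0$, and a tree in $P$ rooted at $p$. For each vertex $x$ of depth $T$ choose $\gamma_x$ and $x^\pm$ as in \eqref{eq:exit}. Let $\alpha_x^\pm$ be the path which follows the tree from $p$ to $x$ and then the segment to $x^\pm$. Call $x$ \emph{successful} if $\gamma_x\Lambda\in\cS$ and the two paths $\alpha_x^\pm$ are near no orbit in $\cS\cup\cB$ other than that of $\gamma_x\Lambda$. We claim that, for a constant $c>0$ and all large $T$,
\begin{equation}\label{eq:prob}
\mathbb P\bigl(\text{$p$ is clear for $\cS\cup\cB$ and no vertex is successful}\bigr)\leq\exp(-c\,2^{T/k}).
\end{equation}

Put $\rho=\ell_2+r_0+a+R$. By (B) and Lemma~\ref{lem:covers}(c), there is a constant integer $h$ such that every vertex of depth $T$ is more than $2\rho+a$ away in $N_T$ from the part of the tree of depth at most $T-h$. Call that part the \emph{top}, and assume $T\geq h+k$. Let $\cE$ consist of the orbits of $\cB$ and all orbits within $\rho$ of the top. We condition on the marks in $\cE$.

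Let $\cZ$ consist of the orbits of $\cB$ and those marked orbits in $\cE$ which have no other marked orbit of $\cE$ within $R$. It contains every orbit of $\cS\cup\cB$ belonging to $\cE$. An orbit near the top has all its $R$-neighbours in $\cE$, so it lies in $\cZ$ exactly when it lies in $\cS\cup\cB$. We may therefore assume that $p$ is clear for $\cZ$, and take the $2^{T/k-1}$ vertices given by Step~1.

By (B) and Lemma~\ref{lem:covers}(c), a ball of fixed radius in $N_T$ contains the images of only boundedly many of these vertices. Discard the boundedly many within $\rho$ of $\cB$. The others are more than $\rho$ away from every orbit in $\cE$. For each of them, let $\cF_x$ be the set of orbits outside $\cE$ within $hL+\rho$ of $x$. It has bounded size and contains the orbit of $\gamma_x\Lambda$. Since orbits have diameter at most $a$, we can keep a fixed positive proportion of the vertices so that the sets $\cF_x$ are disjoint.

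For each retained $x$, consider the event that the orbit of $\gamma_x\Lambda$ is the only marked orbit in $\cF_x$. These events are conditionally independent, and their probabilities are bounded below by a positive constant. Suppose that the event occurs for $x$. All orbits within $R$ of the orbit of $\gamma_x\Lambda$ lie in $\cF_x$, so $\gamma_x\Lambda\in\cS$. No orbit of $\cZ$ is near the arc from $p$ to $x$, and no orbit of $\cE$ is near the segments $[x,x^\pm]$. Any orbit outside $\cE$ which is near $\alpha_x^\pm$ lies in $\cF_x$. Hence $x$ is successful, and \eqref{eq:prob} follows.

Let $x$ be successful. The point $x$ is near $\gamma_x\Lambda$. By Lemma~\ref{lem:covers}(c), every point of the arc from $p$ to $x$ which is near the orbit of $\gamma_x\Lambda$ is within $\ell_1$ of $x$. So the points of $\alpha_x^\pm$ near this orbit lie in a final portion of length at most $\ell'$. As $R>\ell_1+\ell_2+2r_0$, Lemma~\ref{lem:covers}(b) shows that $\gamma_x\Lambda$ is the only copy in the orbit which is near either path.

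\emph{Step 3: all pointed planes.}
By Lemma~\ref{lem:covers}(a), there is a list of $e^{O(T)}$ pointed planes with the following property. Modulo $\Gamma_T$, every pointed plane is the image of a listed $(P,p)$ under an isometry $\eta$ which moves each point of $B(p,LT+\ell_2)$ by less than $1$. Fix a tree for each entry of the list. For large $T$, by \eqref{eq:prob} and the union bound, there is a choice of marks for which the event in \eqref{eq:prob} occurs for no entry and no coset $\beta\Gamma_0$. Fix these marks.

Suppose that $\eta p$ is at distance at least $\ell$ from all members of $\cS\cup\cB$. Then $p$ is clear, so for each $\beta$ there is a successful vertex $x$. The paths $\eta\alpha_x^\pm$ lie in $\eta P$. Since $r_0\geq1$, they meet no member other than $\gamma_x\Lambda$, and they meet that one only in their final portions of length $\ell'$. By \eqref{eq:exit} they end on the two different sides of $\gamma_xC$, at distance at least $\ell$ from it. One of them ends on the side opposite to $\eta p$, which proves (ii).

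Finally, the diameter of $N_T$ tends to infinity, while the two orbits of $\cB$ have diameter at most $a$. So for large $T$ some point is at distance at least $\ell$ from $\cB$, and then (ii) excludes $\cS=\emptyset$. \hfill\qed

\section{Remarks}\label{sec:remarks}

\subsection{Exact values}
Let $\lambda>1$ be such that $\tau=\lambda+\lambda^{-1}$ is an irrational totally real algebraic number whose other conjugates lie in $(-2,2)$. Salem numbers are examples, but integrality is not required. The form
\[
f=x_0^2+\tau x_0x_1+x_1^2+x_2^2+\dots+x_n^2
\]
is admissible over $\Q(\tau)$. It is preserved by the map $(x_0,x_1)\mapsto(-x_1,x_0+\tau x_1)$, extended by the identity, which has translation length $\log\lambda$. So $\log\lambda$ is the systole of a plane-free compact hyperbolic $n$-manifold for every $n\geq3$.

\subsection{Commensurability}
Being plane-free is a commensurability invariant. Our manifolds are therefore incommensurable with all reflection orbifolds, all arithmetic manifolds of the simplest type, the hybrids of \cite{GPS}, and the manifolds of \cite{Ag06,BT,BHW,Do,DH,HZ}. Nevertheless $\Pi<G_K$. Thus each admissible orthogonal group over $K\neq\Q$ contains a cocompact lattice under which no rational hyperplane projects to a closed hypersurface.

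\subsection{Dense planes}
By the theorems of Ratner \cite{Ra} and Shah \cite{Sh}, a plane which is not dense in a compact hyperbolic manifold gives rise to a proper closed totally geodesic submanifold of dimension at least $2$. Hence every plane is dense in the manifolds of Theorem~\ref{thm:main}.

\subsection{Limitations}
The separability statements (S1) and (S2) are used without bounds on the index. We therefore obtain no analogue of the polynomial upper bound for the volume in \cite{BT}. The proof also depends on cocompactness and admissibility. It does not treat $K=\Q$, and it does not decide whether the logarithm of every real algebraic number greater than $1$ is a systole in dimensions $n\geq4$.

\end{document}
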